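# The ribbon genus can exceed the slice genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the higher-genus slice–ribbon conjecture. We construct a knot that bounds a smooth genus two surface in the standard 4-ball but bounds no ribbon surface of genus two. The difference between ribbon genus and slice genus can be arbitrarily large. The obstruction applies to every locally flat surface for which the knot group surjects onto the group of the surface complement.

## 1. Introduction

A smooth, compact, properly embedded surface in $B^4$ is *ribbon* if the radial function restricts to a Morse function on it without local maxima. Following Casson and Gordon [CG2], call a compact, proper, locally flat surface $S\subset B^4$ *homotopy-ribbon* if
$$\pi_1(S^3\setminus\partial S)\to\pi_1(B^4\setminus S)$$
is onto. We do not require $S$ to be connected or orientable. Ribbon surfaces are homotopy-ribbon. A homotopy-ribbon surface has no closed components, as one sees from mod 2 homology.

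For a knot $K$, let $g_4(K)$, $g_r(K)$ and $g_{hr}(K)$ be the least genus of an oriented surface in $B^4$ bounded by $K$ that is, respectively, smooth, ribbon or homotopy-ribbon. Then $g_4\le g_r$ and $g_{hr}\le g_r$. Fox's slice–ribbon conjecture [Fox] says that $g_4=0$ implies $g_r=0$. Its higher-genus form says that
$$g_4(K)=g_r(K)\quad\text{for every knot }K.$$
This is stated in [Car, Conjecture 3.5.10]. It is recorded as open in October 2026 in [DHJM, §2.2.2], where extensive computations are found to be consistent with it.

**Previous results.** Miller and Zupan [MZ] study the implications
$$\text{ribbon}\Rightarrow\text{handle-ribbon}\Rightarrow\text{homotopy-ribbon}\Rightarrow\text{slice}$$
for knots. They characterize the second condition and point out that none of the implications is known to be strict. Fox's conjecture holds for some families, such as two-bridge knots [Lis]. It has potential counterexamples [GST, OS], but those knots are homotopy-ribbon.

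Several obstructions to bounding ribbon surfaces are not known to obstruct general smooth surfaces [CG1, Fr, Eis, GL, PP]. To my knowledge, none has been shown to separate the two notions for any knot, in any genus. One can make an individual surface non-ribbon by adding a knotted sphere, but this says nothing about its boundary.

**New results.**

**Theorem A.** *For every $n\ge1$ there is a knot $K_n$ with the following properties.*

1. *$K_n$ bounds a smooth oriented surface of genus $2n$ in the standard $B^4$.*
2. *Every homotopy-ribbon surface $S$ bounded by $K_n$, orientable or not, has $b_1(S)\ge 4n+n/46$.*

*In particular,*
$$g_4(K_n)\le 2n,\qquad g_r(K_n)\ge g_{hr}(K_n)\ge 2n+\frac n{92}.$$

Thus $g_4(K_1)\le2<3\le g_r(K_1)$, and $g_r-g_4$ is unbounded. Adding an unknotted $\mathbb{RP}^2$ to the surface in (1) shows that the smooth and ribbon nonorientable 4-genera also differ by arbitrarily large amounts. By Freedman's theorem [FQ], the bound in (2) holds in every homotopy 4-ball.

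For links, the conjecture already fails for planar surfaces.

**Theorem B.**

1. *There is a five-component link that bounds a smooth connected planar surface in $B^4$, but no homotopy-ribbon planar surface.*
2. *There is a link that bounds a smooth oriented surface of Euler characteristic $1$ without closed components, but no homotopy-ribbon surface of positive Euler characteristic. So a link that is $\chi$-slice in the sense of [DO] need not be $\chi$-ribbon.*

Fox's original conjecture about disks is not settled here, and neither is the case of knots with slice genus one. I have not tried to optimize the constants or the size of the examples.

**The method.** We use a link containing a tangle $T$ and its mirror image, joined in a zigzag. For any $T$, a cancelling pair of handles produces a smooth surface bounded by this link.

We then choose $T$ so that signatures impose many relations on finite quotients of the group of any competing homotopy-ribbon surface. This uses Casson and Gordon's observation [CG1] that $\pi_1$-surjectivity controls signatures of covers whose degree is not a prime power. It also uses infection at the two ends of an annulus, as in Cochran and Davis [CD].

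Poincaré duality shows that the competing group must nevertheless have many twisted cocycles. For a suitable six-dimensional representation over $\mathbb F_7$, these two requirements are incompatible.

Throughout,
$$M=3^3\cdot7^7,\qquad x^y=y^{-1}xy.$$

## 2. The links

### 2.1. A block and its surface

Let $B$ be a 3-ball with equatorial disk $D$. Write $S^3=\partial(B\times[0,1])$, and draw diagrams on the sphere $\partial(D\times[0,1])$. Choose points $p_1,p_2,p_3$, in this order, in the interior of an arc $I\subset\partial D$. In the rectangle $I\times[0,1]$ take disjoint arcs

- $\alpha$ from $(p_2,1)$ to $(p_1,1)$,
- $\beta$ from $(p_2,0)$ to $(p_3,0)$,
- $\gamma$ from $(p_1,0)$ to $(p_3,1)$.

When $0$ and $1$ are identified, these arcs form one simple closed curve $R$ in the annulus $I\times S^1$. It is essential there. Hence $R$ is isotopic in $\partial B\times S^1$ to $\{\mathrm{pt}\}\times S^1$.

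Let $R_1,\dots,R_4$ be consecutive parallel copies of $R$ in the annulus, with alternating orientations. They meet $\partial B\times\{0\}$ in twelve points, four near each $p_i$. Let $T\subset B$ be any tangle of six arcs with these endpoints, oriented compatibly with the $R_k$.

The *block* $L(T)\subset S^3$ is the union of:

- the tangles $T\times\{0\}$ and $T\times\{1\}$;
- the four parallel copies of each of $\alpha,\beta,\gamma$;
- four small parallel circles $u_1,\dots,u_4$, each encircling all four copies of $\alpha$;
- four small parallel circles $v_1,\dots,v_4$, each encircling all four copies of $\beta$.

The circles are numbered moving away from the $p_2$ end of the arc. In the picture each double line represents four strands, and the right-hand tangle appears as the mirror image of the left-hand one.

```
     B×0                                   B×1
   +-----+                               +-----+
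p1 |     |==========\          /==[u]====|     | p1
   |     |           \        (  α       |     |
p2 |  T  |=======\    \  γ     \=========|  T  | p2
   |     |     β  )    \                 |     |
p3 |     |==[v]==/      \================|     | p3
   +-----+                               +-----+
```

**Lemma 2.1.** *For every $T$, the link $L(T)$ bounds a smooth oriented surface in the standard $B^4$ that has Euler characteristic $6$ and no closed components.*

*Proof.* We build the ball from the outside in. Begin with a collar of $S^3$ containing a collar of $L(T)$. To the inner boundary attach a 1-handle $B\times[0,1]$ along the two balls $B\times\{0,1\}$. Inside this handle add the six strips $T\times[0,1]$.

The inner boundary is now $\partial B\times S^1$. It contains the curves $R_1,\dots,R_4$ and the eight circles $u_i,v_i$. Let $\nu R$ be a tubular neighborhood of $R$ that contains the $R_k$ and misses the eight circles. These circles are parallel to meridians of $\nu R$. Since $R$ is isotopic to $\{\mathrm{pt}\}\times S^1$, they bound eight disjoint disks in the solid torus $(\partial B\times S^1)\setminus\nu R$.

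Attach a 2-handle along $R$ with the framing given by the annulus. Cap off the $R_k$ with four parallel copies of its core, and cap off the $u_i,v_i$ with the eight disks. The two handles cancel, so filling in the inner boundary with a 4-ball gives the standard $B^4$.

The orientations of the pieces agree, and every component meets $L(T)$. There are twelve disks and six strips, so the Euler characteristic is $6$. ∎

### 2.2. The trivial block

For a link $L$, let $\Gamma(L)$ be $\pi_1(S^3\setminus L)$ modulo the squares of all meridians. Let $\Gamma^+(L)$ be the index two subgroup of words of even length in the meridians. It is the fundamental group of the double branched cover of $L$.

Let $T_0\subset D$ consist of six small disjoint arcs $t_{ij}$, for $i=1,2,3$ and $j=1,2$, where $t_{ij}$ joins $R_{2j-1}$ to $R_{2j}$ near $p_i$. Let $m_{ij}\in\pi_1(B\setminus T_0)$ be the Wirtinger meridian of $t_{ij}$.

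The link $L(T_0)$ consists of the circles $u_i,v_i$ and the boundaries of six thin strips, two along each of $\alpha,\beta,\gamma$. The strips miss the circles, so $L(T_0)$ is a 14-component unlink. Name the following Wirtinger generators:

- $a_j$ is the generator at $t_{2j}\times\{1\}$;
- $b_j$ is the generator at $t_{2j}\times\{0\}$;
- $c_j$ is the generator of the $j$th component along $\gamma$;
- $u_i,v_i$ are the generators of the overpassing arcs of the eight circles.

Then $\Gamma(L(T_0))$ is the free product of the fourteen groups of order two that they generate. Put
$$a=a_1a_2,\quad b=b_1b_2,\quad c=c_1c_2,\quad u=u_1u_2u_3u_4,\quad v=v_1v_2v_3v_4 .$$

Passing through the circles conjugates a meridian by $u$ or by $v$. So the two inclusions of $B\setminus T_0$ send $(m_{1j},m_{2j},m_{3j})$ to
$$(c_j,\ b_j,\ b_j^{\,v})\ \text{ at }B\times\{0\},\qquad (a_j^{\,u},\ a_j,\ c_j)\ \text{ at }B\times\{1\}.$$

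Set $x_i=m_{i1}m_{i2}$. We will use the following eight words.

| | Word | Image at $B\times\{0\}$ | Image at $B\times\{1\}$ |
|---|---|---|---|
| T1 | $m_{12}m_{22}$ | $c_2b_2$ | $a_2^{\,u}a_2$ |
| T2 | $m_{32}m_{22}$ | $b_2^{\,v}b_2$ | $c_2a_2$ |
| T3 | $x_2$ | $b$ | $a$ |
| T4 | $x_3$ | $b^v$ | $c$ |
| T5 | $x_1x_2^{-1}$ | $cb^{-1}$ | $a^ua^{-1}$ |
| T6 | $x_3x_2^{-1}$ | $b^vb^{-1}$ | $ca^{-1}$ |
| T7 | $x_1x_2^{-2}$ | $cb^{-2}$ | $a^ua^{-2}$ |
| T8 | $x_3x_2^{-2}$ | $b^vb^{-2}$ | $ca^{-2}$ |

Represent their conjugacy classes by disjoint curves $\eta_1,\dots,\eta_8\subset B\setminus T_0$. After crossing changes among these curves, which preserve their homotopy classes, we may assume that they form an unlink in $B$.

### 2.3. Three modifications

**Twists.** An *$M$-twist* inserts $\pm M$ half twists between two parallel, coherently oriented strands. Since $M$ is odd, it merges their components if these are distinct.

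Let $T_1$ be obtained from $T_0$ by two $M$-twists, one between $t_{11}$ and $t_{31}$ and one between $t_{12}$ and $t_{32}$. Perform them in disjoint thin neighborhoods of arcs joining these strands, away from the $\eta_k$. In $L(T_1)$ the components of $a_j,b_j,c_j$ are merged for each $j$. Thus $L(T_1)$ has ten components.

**Infection.** To *infect* along an unknot $\eta$ by a knot $J$, replace a tubular neighborhood of $\eta$ by the exterior $E_J$. The meridian of $J$ is glued to the longitude of $\eta$, and the longitude of $J$ to the meridian of $\eta$. Infection along an unlink inside a ball gives a ball again. Hence infecting $T_0$ or $T_1$ along the $\eta_k$ gives another tangle to which Lemma 2.1 applies.

**Fusion.** Take a ball meeting a link in a trivial 2-braid whose coherently oriented strands lie on different components. Replace this braid by
$$\sigma_1^{M}\sigma_2\sigma_1^{-M}\sigma_2^{-1}$$
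with the third position closed up inside the ball. Regard each letter $\sigma_2^{\pm1}$ as a half-twisted band. Let $\theta$ be a small circle around the band of $\sigma_2$. Infection along $\theta$ ties a knot in that band.

With or without this knot, cutting the two bands gives back the old link together with a split unknot. So a surface bounded by the old link extends, by one disk and two oriented bands, to a surface bounded by the new link. Abstractly this adds a single band joining the two original strands. It merges the two link components and lowers the Euler characteristic by one.

### 2.4. The examples

Let $J$ be a knot with Seifert matrix
$$\begin{pmatrix}1&1\\0&M^2\end{pmatrix}.$$
It has two properties that we need.

**(J1)** Its Alexander polynomial $M^2(1-t)^2+t$ is a unit in $\mathbb F_q[t^{\pm1}]$ for $q=3,7$.

**(J2)** At every $M$th root of unity $\omega\ne1$, its Levine–Tristram form is nonsingular of signature $2$.

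For (J2), the form has positive diagonal entries and determinant $|1-\omega|^2(M^2|1-\omega|^2-1)$. This is positive because $|1-\omega|\ge 2\sin(\pi/M)>1/M$.

Start with the split union of $n\geq 1$ blocks, each equal to $L(T_0)$ or $L(T_1)$. Perform $f\ge0$ fusions in disjoint balls away from the tangle balls. Call the resulting link $\Lambda_0$.

A *test* is either a pair of curves $\eta_k\times\{0,1\}$ in one of the blocks, or a single curve $\theta$ in one of the fusions. Number the tests $1,\dots,\ell$, where $\ell=8n+f$.

Given positive integers $N_1,\dots,N_\ell$, infect along the $j$th test by the connected sum $J_j$ of $N_j$ copies of $J$. For a pair of curves, this means infecting the tangle in $B$ and using the resulting tangle at both ends. The two copies of $E_{J_j}$ therefore have opposite orientations in $S^3$. Call the resulting link $\Lambda$.

By Lemma 2.1 and the description of fusion, $\Lambda$ bounds a smooth oriented surface $F\subset B^4$ without closed components, and
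$$\chi(F)=6n-f. \tag{1}$$

**Theorem 2.2.** *The integers $N_j$ can be chosen so that every homotopy-ribbon surface $S$ bounded by $\Lambda$ satisfies*
$$\chi(S)\le 6n-f-\frac n{46}.$$

The proof occupies Sections 3–5.

## 3. Finite quotients of the link group

Call a homomorphism $\varphi$ from $\Gamma(L)$ to a group *admissible* if $\varphi(\Gamma^+(L))$ has order dividing $M$.

Let $U$ be the link obtained from $\Lambda_0$ by undoing all $M$-twists, including the twists $\sigma_1^{\pm M}$ in the fusions. It is the split union of $n$ copies of $L(T_0)$ and $f$ unknots. Thus $\Gamma(U)$ is a free product of $14n+f$ groups of order two.

**Lemma 3.1.** *The admissible homomorphisms from $\Gamma(\Lambda)$, from $\Gamma(\Lambda_0)$ and from $\Gamma(U)$ to any given group are in bijection. Corresponding homomorphisms have the same image. They agree on loops outside the twist balls and the infection regions.*

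*Proof.* Collapsing each $E_{J_j}$ to a solid torus gives a surjection $\Gamma(\Lambda)\to\Gamma(\Lambda_0)$. Its kernel is normally generated by the commutator subgroups of the groups $\pi_1(E_{J_j})$.

Every infection curve is an even word in meridians. So an admissible homomorphism sends $\pi_1(E_{J_j})$ onto a group of order dividing $M$, and such a group is solvable. If it were nonabelian, its commutator subgroup would surject onto $\mathbb Z/q$ for $q=3$ or $7$. The infinite cyclic cover of $E_{J_j}$ would then have nonzero first homology over $\mathbb F_q$, contradicting (J1). Hence admissible homomorphisms factor through $\Gamma(\Lambda_0)$.

The rest is the familiar invariance of colorings under twist moves; compare [DP]. Suppose two strands enter a twist region with meridians $x,y$, both involutions. After $M$ half twists the meridians are $(xy)^{\pm M}x$ and $(xy)^{\pm M}y$. An admissible homomorphism kills $(xy)^M$. It therefore satisfies the Wirtinger relations both with and without the twist. ∎

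Represent the generators of $\Gamma(U)$ by meridian loops outside the twist balls and infection regions. We can then regard them, and words in them, as elements of $\Gamma(\Lambda)$.

In $\Gamma(U)$, each curve $\theta$ represents, up to conjugacy and inversion, the product of the two meridians entering its crossing. One of these is the generator of the extra unknot. The other is a word in the $14n$ block generators. This gives the following fact.

**(G)** If an admissible homomorphism kills every $\theta$, then its image is generated by the images of the $14n$ block generators.

## 4. Two constraints on a homotopy-ribbon surface

Let $S$ be a homotopy-ribbon surface bounded by $\Lambda$. It has a normal bundle [FQ, §9.3]. Write $\Gamma=\Gamma(\Lambda)$, and let $G$ be $\pi_1(B^4\setminus S)$ modulo the squares of meridians.

Let $W$ be the double cover of $B^4$ branched over $S$. It is a compact oriented topological 4-manifold with connected boundary $Y$. The even subgroup $G^+$ is $\pi_1(W)$. Both $\Gamma\to G$ and $\pi_1(Y)\to\pi_1(W)$ are onto.

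Call a homomorphism from $G$ admissible if its pullback to $\Gamma$ is admissible.

### 4.1. Signatures force relations

**Proposition 4.1.** *The $N_j$ can be chosen so that the following holds. Let $S$ be any homotopy-ribbon surface bounded by $\Lambda$ with $\chi(S)\ge5n-f$, and let $\varphi$ be any admissible homomorphism from $G$. Then:*

1. *$\varphi$ kills every curve $\theta$.*
2. *In every block and every row T1–T8, $\varphi$ kills the image at $B\times\{0\}$ if and only if it kills the image at $B\times\{1\}$.*

*Proof.* We use the von Neumann $\rho$-invariant of a closed oriented 3-manifold with a homomorphism to a finite group $O$. It is additive under disjoint union and changes sign with orientation. We need two standard facts; see [CG1, COT, CO].

- If the pair bounds a compact oriented topological 4-manifold $\Omega$ over $O$, with associated $O$-cover $\widetilde\Omega$, then
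$$\rho=\operatorname{sign}(\widetilde\Omega)/|O|-\operatorname{sign}(\Omega).$$
- For zero surgery on a knot and a homomorphism with cyclic image of order $o$, the invariant is, up to a sign convention, the average of the Levine–Tristram signatures over all $o$th roots of unity.

Put $O=\varphi(G^+)$, and let $Y_0$ be the double branched cover of $\Lambda_0$. By Lemma 3.1, $\varphi$ induces a surjection $\pi_1(Y_0)\to O$. There are only finitely many such surjections up to isomorphism, because $|O|\le M$. In this proof, *bounded* means bounded independently of the $N_j$, of $S$ and of $\varphi$.

*The number $\rho(Y,\varphi)$ is bounded.* Consider the $O$-covers $\widetilde W$, $\widetilde Y$ and $\widetilde Y_0$. The manifold $\widetilde Y$ is obtained from $\widetilde Y_0$ by replacing solid tori with cyclic covers of the $E_{J_j}$, of degrees dividing $M$. By (J2) these covers are rational homology circles. Mayer–Vietoris, applied to the collapsing map, gives $b_1(\widetilde Y)=b_1(\widetilde Y_0)$. This number is bounded.

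Since $\pi_1(\widetilde Y)\to\pi_1(\widetilde W)$ is onto, we have $b_1(\widetilde W)\le b_1(\widetilde Y)$ and $b_3(\widetilde W)=0$. Also $\chi(W)=2-\chi(S)$ is bounded above. Therefore
$$b_2(\widetilde W)=|O|\chi(W)-1+b_1(\widetilde W)$$
is bounded. The same argument bounds $b_2(W)$. Hence $\rho(Y,\varphi)$ is bounded.

*The effect of the infections.* Each infection curve has two lifts to $Y_0$, so there are at most $4\ell$ lifts. For each lift, take the product of an interval with the zero surgery on the infecting knot, suitably oriented. Glue it to $Y_0\times[0,1]$ by identifying the surgery solid torus with a neighborhood of the lift. This is the usual cobordism over $O$ from the disjoint union of $Y_0$ and the zero surgeries to $Y$.

By Mayer–Vietoris, the second homology of a degree $m$ cover of this cobordism has rank at most $4\ell m$ modulo classes from the boundary. So the signature defect of the cobordism is at most $8\ell$ in absolute value.

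Write $o(\eta)$ for the order of $\varphi(\eta)$. By (J2), a lift of a curve $\eta$ in the $j$th test contributes $\pm2N_j(1-1/o(\eta))$. The two lifts contribute equally: they are conjugate in $\Gamma$, and the covering involution preserves orientation. The two curves of a pair contribute with opposite signs. Define
$$
\Delta_j=\begin{cases}
\dfrac1{o(\eta\times\{0\})}-\dfrac1{o(\eta\times\{1\})}&\text{if the $j$th test is a pair }\eta\times\{0,1\},\\[2ex]
1-\dfrac1{o(\theta)}&\text{if the $j$th test is a curve }\theta.
\end{cases}
$$

Since $\rho(Y,\varphi)$ and $\rho(Y_0,\varphi)$ are bounded, there is a constant $C$, independent of the $N_j$, $S$ and $\varphi$, such that
$$\Big|\sum_j\pm N_j\Delta_j\Big|\le C.$$

Each $\Delta_j$ lies in $\frac1M\mathbb Z\cap[-1,1]$. Choose the $N_j$ successively so that
$$N_j>M\Big(C+\sum_{i<j}N_i\Big).$$
If some $\Delta_j$ were nonzero, the last nonzero term would violate the bound. So all $\Delta_j$ vanish, which gives both conclusions. ∎

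We fix these $N_j$ from now on.

### 4.2. Duality forces cocycles

For a module $V$, let $Z^1(G,V)$ be the space of maps $\delta\colon G\to V$ satisfying $\delta(gh)=\delta(g)+g\delta(h)$. Write $z(G,V)$ for its dimension. Then
$$z(G,V)=\dim H^1(G;V)+\dim V-\dim H^0(G;V).$$

**Proposition 4.2.** *Let $V$ be a finite-dimensional representation of $G$ over a field of odd characteristic. Suppose that the $(-1)$-eigenspace of every meridian has dimension $\kappa$. Then*
$$z(G,V)+z(G,V^*)\ \ge\ z(\Gamma,V)+\kappa\,\chi(S).$$

*Proof.* The covering involution acts on the cohomology of $W$, $Y$ and $(W,Y)$ with coefficients in $V$. Write $h^i$ for the dimension of the invariant part of $H^i$. Taking invariants is exact because $2$ is invertible. In degrees $0$ and $1$, the invariant cohomology of $W$ is that of $G$, and the invariant cohomology of $Y$ is that of $\Gamma$.

The involution preserves orientation, so Poincaré–Lefschetz duality gives
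$$h^i(W,Y;V)=h^{4-i}(W;V^*).$$
The left side vanishes for $i=0,1$, because $\pi_1(Y)\to\pi_1(W)$ is onto. Thus $h^3(W;V^*)=h^4(W;V^*)=0$.

Let $d=\dim V$. We compute the Euler characteristic of the invariant cohomology by splitting $W$ along the boundary of a neighborhood of the branch surface.

- Over the exterior of $S$ the involution is free. This part contributes $d(1-\chi(S))$.
- The neighborhood contributes the cohomology of $S$ with coefficients in the $(+1)$-eigenspaces of the meridians. This gives $(d-\kappa)\chi(S)$.
- The circle bundle between them contributes $0$.

The total is $d-\kappa\chi(S)$, for both $V$ and $V^*$. Hence
$$h^2(W;V^*)=z(G,V^*)-\kappa\chi(S).$$

Finally, $H^0(\Gamma;V)=H^0(G;V)$. The exact sequence of the pair now gives
$$z(\Gamma,V)-z(G,V)=h^1(Y;V)-h^1(W;V)\le h^2(W,Y;V)=z(G,V^*)-\kappa\chi(S).\qquad∎$$

We also need the following fact about trivial coefficients:
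$$H^2(G;\mathbb F_3)=0. \tag{2}$$
Indeed, this group is the invariant part of $H^2(G^+;\mathbb F_3)$. That injects into the invariant part of $H^2(W;\mathbb F_3)$, which is $H^2(B^4;\mathbb F_3)=0$.

## 5. Proof of Theorem 2.2

Let $S$ be a homotopy-ribbon surface bounded by $\Lambda$, and put
$$s=6n-f-\chi(S).$$
Suppose for a contradiction that $s<n/46$. Then Proposition 4.1 applies to $S$. We cite its second conclusion by the row names T1–T8.

On a first reading one may take $n=1$. In that case Step 1 gives $s=0$, and there are no exceptional blocks.

### Step 1. Coordinates for cocycles

Call a finite $G$-module $V$ over $\mathbb F_3$ or $\mathbb F_7$ *small* if
$$|V|\cdot\big|\text{image of }G^+\text{ in }GL(V)\big|\quad\text{divides }M.$$
Subquotients and duals of small modules are small.

A cocycle $\delta$ defines an affine action on $V$, in which $g$ acts by $x\mapsto gx+\delta(g)$. If $V$ is small, this action is an admissible homomorphism. So T1–T8 apply to it.

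The value of a cocycle on a meridian lies in the $(-1)$-eigenspace of that meridian. For the free product $\Gamma(U)$, there is no other condition on the values at the generators. If $V$ is small and these eigenspaces all have dimension $\kappa$, Lemma 3.1 therefore gives $z(\Gamma,V)=\kappa(14n+f)$. Proposition 4.2 becomes
$$z(G,V)+z(G,V^*)\ge\kappa(20n-s). \tag{3}$$

Call the following ten generators of a block its *principal generators*:
$$a_2,\ b_2,\ c_2,\ b_1,\quad u_2,u_3,u_4,\quad v_2,v_3,v_4.$$
Say that $V$ is *tame* on a block if, on each composition factor of $V$, the eight generators $a_j,b_j,c_j,u_1,v_1$ of that block all act in the same way.

**Lemma 5.1.** *Let $V$ be small and let $\delta\in Z^1(G,V)$.*

1. *Suppose that in some block $a_2,b_2,c_2,u_1,v_1$ act on $V$ by the same map $r$, and that $\delta(a_2)=\delta(b_2)=\delta(c_2)=0$. Then $r$ fixes $\delta(u)$ and $\delta(v)$. If also $\delta(u_2)=\delta(u_3)=\delta(u_4)=0$, then $\delta(u_1)=\delta(u)=0$. The same holds for $v$.*
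2. *Suppose $V$ is tame on a set $\mathcal B$ of blocks. If $\delta$ vanishes on the principal generators of the blocks in $\mathcal B$, and on all fourteen generators of every other block, then $\delta=0$.*

*Proof.* (1) In the affine action, $c_2b_2$ and $c_2a_2$ act trivially. By T1 and T2, the affine maps $u$ and $v$ commute with the linear map $r$. Evaluating at the origin shows that $r$ fixes $\delta(u)$ and $\delta(v)$. Under the extra hypothesis, $\delta(u)=\delta(u_1)$ is also negated by $r$, so it is zero.

(2) First let $V$ be simple, and consider a block in $\mathcal B$. By (1), $\delta(u_1)=\delta(v_1)=0$. The element $b$ acts trivially in the affine action. By T3 and T4, so do $a$ and $c$. Thus $\delta(a_1)=\delta(c_1)=0$.

Now $\delta$ vanishes on all $14n$ block generators. By Proposition 4.1(1) and (G), it vanishes identically.

For general $V$, apply this to a simple quotient of $V$. It shows that $\delta$ takes values in a proper submodule, and we conclude by induction on dimension. ∎

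Suppose $V$ is small, all meridians have $(-1)$-eigenspaces of dimension $\kappa$, and $V$ is tame on a set of $n-t$ blocks. By Lemma 5.1(2), evaluation on generators embeds $Z^1(G,V)$ in a direct sum
$$C_1(V)\oplus\dots\oplus C_n(V).$$
For a block in the set, $C_i(V)$ is the sum of the $(-1)$-eigenspaces of its ten principal generators. For any other block it is the sum over all fourteen generators. The total dimension is $\kappa(10n+4t)$.

The same holds for $V^*$. By (3),
$$\operatorname{codim}Z^1(G,V)+\operatorname{codim}Z^1(G,V^*)\le\kappa(8t+s). \tag{4}$$

We will combine (4) with an elementary fact. A subspace of codimension $k$ in a direct sum projects onto the sum of all but at most $k$ of the summands. To see this, span a complement by $k$ vectors, each lying in a single summand, and discard those summands.

### Step 2. Fox colorings

For $q=3,7$, let $\mathbb F_q^-$ be the one-dimensional module on which all meridians act by $-1$. Its cocycles are Fox colorings. It is small, self-dual and tame on every block, with $\kappa=1$.

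By (4), we have $s\ge0$, and each of the two cocycle spaces has codimension at most $s/2$. Hence there is a set $\mathcal B$ of $n-t$ blocks, with
$$t\le s,$$
that has the following property. For both $q=3$ and $q=7$, any values on the principal generators of the blocks in $\mathcal B$ are simultaneously attained by some cocycle in $Z^1(G,\mathbb F_q^-)$.

### Step 3. A six-dimensional representation

Let $V_0=\mathbb F_7^3$ have basis $e_i$, for $i\in\mathbb Z/3$. Noting that $2^3=1$ in $\mathbb F_7$, define
$$Xe_i=e_{i+1},\qquad Ze_i=2^ie_i,\qquad Pe_i=e_{-i}.$$
Then $ZX=2XZ$, and conjugation by $P$ inverts $X$ and $Z$. The group $H=\langle X,Z,P\rangle$ has order $54$. Its quotient by the scalars $\langle2\rangle$ is
$$\overline H=\mathbb F_3^2\rtimes\{\pm1\}.$$
Each involution in $\overline H$ has a unique lift to an involution in $H$. All involutions in $H$ are conjugate to $P$.

Consider the involutions
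$$r_1=P,\qquad r_2=ZPZ^{-1},\qquad r_3=ZXPZ^{-1},\qquad r_4=XP.$$
We have $r_4r_1r_2r_3=XZX^{-1}Z^{-1}=\tfrac12$. This is a scalar, so also
$$r_1r_2r_3r_4=\tfrac12. \tag{5}$$

**An action on $V_0$.** A pair of cocycles with values in $\mathbb F_3^-$ defines an admissible homomorphism $G\to\overline H$. By Step 2 we can choose it so that, in every block of $\mathcal B$,
$$a_2,b_2,c_2,b_1\mapsto P,\qquad u_i,v_i\mapsto r_i\quad(i=2,3,4).$$
By T3 and T4, also $a_1,c_1\mapsto P$. By T1 and T2, the images of $u$ and $v$ are elements of $\mathbb F_3^2$ that commute with $P$, so they are trivial. Then (5) shows that $u_1,v_1\mapsto r_1=P$.

By (2), this homomorphism lifts to the central extension $H$. Meridians have order two, so the same formulas hold for the lift. This makes $V_0$ a $G$-module.

**An action on dual numbers.** By Step 2, choose $\psi\in Z^1(G,\mathbb F_7^-)$ such that, in every block of $\mathcal B$, we have $\psi(b_1)=1$ and $\psi$ vanishes on the other nine principal generators.

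By Lemma 5.1(1), $\psi(u_1)=\psi(v_1)=0$. So $u$ and $v$ act trivially in the affine action of $\psi$. Then T5 and T6 show that $a,b,c$ have the same image. Therefore
$$\psi(a_1)=\psi(b_1)=\psi(c_1)=1.$$

Let $A=\mathbb F_7[\varepsilon]/(\varepsilon^2)$, with the conjugation $\bar\varepsilon=-\varepsilon$. Let $g\in G$ act on $A$ by
$$\lambda\mapsto(1+\psi(g)\varepsilon)\lambda\quad\text{if $g$ is even},\qquad \lambda\mapsto(1+\psi(g)\varepsilon)\bar\lambda\quad\text{if $g$ is odd}.$$
The cocycle identity says that this is an action.

**The module $V$.** Put
$$V=V_0\otimes_{\mathbb F_7}A.$$
It has order $7^6$, and the image of $G^+$ has order dividing $27\cdot7$. So $V$ is small.

The quotient $V/\varepsilon V$ is $V_0$. The submodule $\varepsilon V$ is $V_0$ twisted by the sign character. The $(-1)$-eigenspace of $P$ is a line, so
$$\kappa(\varepsilon V)=2,\qquad\kappa(V)=3.$$

In every block of $\mathcal B$, the linear action on $V$ is as follows:

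- $a_2,b_2,c_2,u_1,v_1$ act by $r=P\otimes(\text{conjugation})$;
- $a,b,c$ act as multiplication by $1+\varepsilon$;
- $u,v$ act as multiplication by $\tfrac12$, by (5).

In particular, $V$ and $\varepsilon V$ are tame on $\mathcal B$. By (4), their cocycle spaces have codimensions at most $27s$ and $18s$, respectively. Since
$$|\mathcal B|-27s-18s\ge n-46s>0,$$
there is a block $i\in\mathcal B$ for which both evaluation maps
$$Z^1(G,V)\to C_i(V),\qquad Z^1(G,\varepsilon V)\to C_i(\varepsilon V) \tag{6}$$
are onto. We work in this block from now on.

### Step 4. The contradiction

**A first cocycle.** The vector
$$x=Z(e_1-e_2)=2e_1-4e_2\in V_0\otimes1$$
is negated by $u_2$. By (6), there is $\delta_0\in Z^1(G,V)$ with $\delta_0(u_2)=x$ that vanishes on the other nine principal generators.

By Lemma 5.1(1), $\delta_0(v)=0$, and $\delta_0(u)=\delta_0(u_1)+rx$ is fixed by $r$. Since $r$ negates $\delta_0(u_1)$, it follows that
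$$w:=\delta_0(u)=\tfrac12(x+rx)=-(e_1+e_2).$$
In particular,
$$\varepsilon w\ne0. \tag{7}$$

Let $\delta\in Z^1(G,V)$ be any cocycle with $\delta(u)=w$ and $\delta(v)=0$. The cocycle identity gives
$$\delta(a^u)=u^{-1}\big(\delta(a)+(a-1)\delta(u)\big)=2\delta(a)+2\varepsilon w,\qquad\delta(b^v)=2\delta(b).$$
The elements $a,b,c,a^u,b^v$ all have linear part $1+\varepsilon$. So two of them have the same affine action exactly when $\delta$ agrees on them. Thus T5 and T6 say, respectively,
$$\delta(c)=\delta(b)\iff\delta(a)=-2\varepsilon w, \tag{8}$$
$$\delta(b)=0\iff\delta(c)=\delta(a). \tag{9}$$

We have $\delta_0(b)=0$. By (9), there is a vector $y$ with
$$\big(\delta_0(a),\delta_0(b),\delta_0(c)\big)=(y,0,y).$$
In the induced affine action on $V/\varepsilon V$, the element $b$ acts trivially. By T3 so does $a$, and hence $y\in\varepsilon V$. Moreover, $y=\delta_0(a_1)$ is negated by $a_1$, which has the same linear action as $b_1$.

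**A second cocycle.** By (6), there is $\delta_1\in Z^1(G,\varepsilon V)$ with $\delta_1(b_1)=y$ that vanishes on the other nine principal generators. Lemma 5.1(1) gives $\delta_1(u)=\delta_1(v)=0$.

In the affine action of $\delta_1$ on $\varepsilon V$, the elements $a,b,c$ are translations, while $u$ and $v$ are multiplication by $\frac12$. So $a^u=a^2$ and $b^v=b^2$ in this action. By T7 and T8, we get $c=b^2$ and $c=a^2$ in this action. Therefore
$$\big(\delta_1(a),\delta_1(b),\delta_1(c)\big)=(y,y,2y).$$

**Their difference.** The cocycle $\delta=\delta_0-\delta_1\in Z^1(G,V)$ satisfies $\delta(u)=w$, $\delta(v)=0$ and
$$\big(\delta(a),\delta(b),\delta(c)\big)=(0,-y,-y).$$
Now (8) gives $2\varepsilon w=0$, contradicting (7). This proves Theorem 2.2. ∎

**Remark.** The choice of the scalar $\frac12$ has a geometric explanation, which the proof does not use. In the complement of the smooth surface of Lemma 2.1, the 1-handle contributes a loop $g$. For the trivial tangle, the 2-handle contributes the relation $vg^2=gu$. If $u$ and $v$ act by $\frac12$ and $g$ acts trivially, then $\delta(g)$ cancels from the corresponding cocycle equation. So the smooth surface has nonzero cocycles that vanish on its boundary. A homotopy-ribbon surface has no such cocycles.

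## 6. Proofs of Theorems A and B

*Proof of Theorem A.* Use $n$ copies of $L(T_1)$. They have $10n$ components in total. Perform $f=10n-1$ fusions to obtain a knot, and let $K_n=\Lambda$.

The surface $F$ has connected boundary and no closed components, so it is connected. By (1), $\chi(F)=1-4n$. Hence $F$ has genus $2n$.

A homotopy-ribbon surface $S$ bounded by $K_n$ is also connected. Theorem 2.2 gives
$$b_1(S)=1-\chi(S)\ge4n+n/46.\qquad∎$$

*Proof of Theorem B.* Use one copy of $L(T_0)$. Before any fusion, the surface of Lemma 2.1 consists of eight disks and two other components. Each of the latter is made of two disks and three strips and has three boundary circles, so it is a pair of pants.

(1) Perform nine fusions that connect these ten surface components. The resulting surface is connected and oriented, with five boundary circles and Euler characteristic $-3$. So it is planar. Every planar surface with five boundary circles has Euler characteristic at least $-3$. By Theorem 2.2, every homotopy-ribbon surface bounded by this link has Euler characteristic at most $-4$.

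(2) Perform five fusions instead. Then $\chi(F)=1$, while Theorem 2.2 gives $\chi(S)\le0$ for every homotopy-ribbon surface $S$ with the same boundary. ∎
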